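\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\HH}{{\cal H}}
\newcommand{\NN}{{\cal N}}
\newcommand{\RR}{{\cal R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Completeness of Coherent States for Complex Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}\noindent
Perelomov's conjectured volume criterion for the completeness of lattice subsystems of coherent states is proved for the groups $SU(n,1)$ in every dimension, including the critical case. The lattice is assumed to have a spectral gap and a large injectivity radius at the base point; this covers all but finitely many principal congruence subgroups of an arithmetic group. For these lattices the volume also decides when the subsystem is a frame or a Riesz sequence. An example shows that for arbitrary lattices the conjecture is false.
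\end{abstract}

\section{Introduction}

A square-integrable system of coherent states contains far more vectors than are needed to expand a state. The natural way to thin it out is to keep only the orbit of a lattice $\Gamma$.

When he introduced coherent states for arbitrary Lie groups, Perelomov [1, Section 2] asked whether the completeness of such a subsystem is decided by two numbers: the volume $V$ of the quotient and the constant $d$ in the resolution of the identity. He suggested that the subsystem is incomplete for $V>d$, and that for $V<d$ it is complete even after finitely many states are removed. He singled out $V=d$ as a separate problem.

The answer is known in complex dimension one. The Weyl group was treated in [2,3]. The group $SU(1,1)$ was treated in [4--6], and Jones [7] gave the full statement with the critical case. The proofs use Jensen's formula, automorphic forms vanishing exactly on an orbit, or division by a linear factor. These tools do not carry over to several variables, where a holomorphic function cannot have an isolated zero.

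In higher dimensions von Neumann algebra methods show that $V\le d$ is necessary for completeness, and that under this condition {\em some} vector has a complete orbit [8--10]. They do not say whether a coherent state is such a vector. The general conditions for interpolation in Bergman spaces of the ball [11] do not determine the threshold either. To our knowledge the criterion has not been established for any lattice in a simple group whose symmetric space has complex dimension greater than one.

Here we establish it for $SU(n,1)$, for all lattices with a spectral gap and a sufficiently large injectivity radius at the base point. The subsystem is complete exactly when $V\le d$. It is a Riesz sequence exactly when $V>d$, and for a compact quotient it is a frame exactly when $V<d$. In the language of function theory, these are exact uniqueness, interpolation and sampling theorems for lattice orbits in the weighted Bergman spaces of the ball.

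The idea is as follows. If completeness failed at $V=d$, there would be both a holomorphic function vanishing on the orbit and a linear relation among the states. The relation, swept onto the boundary sphere, gives a harmonic function of slow growth. The vanishing function forces this harmonic function to oscillate over a fixed proportion of the quotient. By the spectral gap a random walk meets this set so often that slow growth is impossible.

Section 2 contains the statement and three general lemmas. The critical case is proved in Section 3, and the rest is deduced from it in Section 4. Section 5 gives a counterexample to the unrestricted conjecture.

\section{General Properties of Lattice Subsystems}

We begin with standard facts about the ball [12,13]. Let $B$ be the unit ball of ${\mathbb C}^n$ and $S$ its boundary. Let $v$ and $\sigma$ be the normalized volume and surface measures, and put $h(w)=1-|w|^2$. We write $\|\cdot\|_p$ for the norm of $L^p(\sigma)$, and $F_r(\zeta)=F(r\zeta)$. The automorphism group $G=PU(n,1)$ of $B$ contains an involution $\varphi_x$ exchanging $0$ and $x$, and
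\[
1-\la\varphi_xw,\varphi_xw'\ra=\frac{h(x)\,(1-\la w,w'\ra)}{(1-\la w,x\ra)(1-\la x,w'\ra)}. \tag{1}
\]
The invariant distance $\rho$ is given by $h(\varphi_xy)=\cosh^{-2}\rho(x,y)$. In the coordinates $w=\zeta\tanh t$ the invariant measure is
\[
d\tau=h^{-n-1}dv=2n\sinh^{2n-1}t\,\cosh t\,dt\,d\sigma\le 2n\,h^{-n}\,dt\,d\sigma . \tag{2}
\]
When $x$ moves a distance at most $1$, the quantities $h(x)$ and $|1-\la w,x\ra|$ change by bounded factors, uniformly in $w\in\bar B$. The mean over the sphere of radius $t$ is
$A_tu(x)=\int_Su(\varphi_x(\zeta\tanh t))\,d\sigma(\zeta)$.

Put $P(x,w)=h(x)^n|1-\la x,w\ra|^{-2n}$ and $P[g](x)=\int_SP(x,\zeta)g(\zeta)\,d\sigma(\zeta)$. Then
\[
P[g](x)=\int_Sg\circ\varphi_x\,d\sigma,\qquad P[g]\circ\varphi_x=P[g\circ\varphi_x],\qquad
|P[g](x)|\le Ch(x)^{-n/p}\|g\|_p, \tag{3}
\]
and $A_tP[g]=P[g]$. If $f$ is holomorphic near $\bar B$, then $f=P[f]$ and so $|f|\le P[|f|]$. We also use, for $a>0$ and $w,w'\in\bar B$,
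\[
\int_S\frac{d\sigma(\zeta)}{|1-\la w,\zeta\ra|^{n+a}}\le C_a\,h(w)^{-a},\qquad |w-w'|^2\le2|1-\la w,w'\ra| ; \tag{4}
\]
the first estimate is [12, 1.4.10]. For a Lipschitz function $g$ on $\bar B$ they give
\[
|P[g](w)-g(w)|\le C\,{\rm Lip}(g)\,h(w)^{1/2}. \tag{5}
\]

For real $\nu>n$ let $\HH_\nu$ be the space of holomorphic functions on $B$ with finite norm
\[
\|f\|^2=\frac1d\int_B|f|^2h^\nu\,d\tau,\qquad d=\frac{n!}{(\nu-1)(\nu-2)\cdots(\nu-n)}. \tag{6}
\]
The coherent states are the unit vectors $e_x(w)=h(x)^{\nu/2}(1-\la w,x\ra)^{-\nu}$. They satisfy $\la f,e_x\ra=h(x)^{\nu/2}f(x)$, so (6) is the resolution of the identity, and $d$ is the constant of [1].\footnote{For $n=1$ one has $\nu=2k$ in the notation of [1, Section 5], where the invariant measure is $\pi\tau$. The ratio $V/d$ does not depend on this normalization.}
The operators $U_gf=(f\circ g)\,e_{g^{-1}0}$, $g\in G$, are unitary and realize the scalar holomorphic discrete series, as a projective representation. Moreover,
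\[
|U_gf|^2h^\nu=(|f|^2h^\nu)\circ g,\qquad U_g^*e_x=\theta\,e_{gx}\quad\mbox{with }|\theta|=1. \tag{7}
\]

Let $\Gamma\subset G$ be a lattice, $X=\Gamma\backslash B$, $V=\tau(X)$ and $\Lambda=\Gamma z$. The system $\{e_\lambda\}_{\lambda\in\Lambda}$ is a {\em frame} if $\sum|\la f,e_\lambda\ra|^2$ is comparable with $\|f\|^2$. It is a {\em Riesz sequence} if $\|\sum c_\lambda e_\lambda\|^2$ is comparable with $\sum|c_\lambda|^2$.

\medskip\noindent{\bf Theorem 1.} {\em For every $n\ge1$ and $\omega>0$ there is a number $L$ with the following property. Suppose that}
\begin{itemize}
\item[(a)] $\rho(z,\gamma z)\ge L$ {\em for all $\gamma\in\Gamma$, $\gamma\ne1$;}
\item[(b)] {\em the Laplacian on the space $L^2_0(X)$ of functions with mean zero has its spectrum in $[\omega,\infty)$.}
\end{itemize}
{\em Then for every $\nu>n$ the system $\{e_\lambda\}_{\lambda\in\Lambda}$}
\begin{itemize}
\item[(i)] {\em is complete if and only if $V\le d$, and then it stays complete after any finite set of states is removed;}
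\item[(ii)] {\em is a Riesz sequence if and only if $V>d$;}
\item[(iii)] {\em is a frame if and only if $V<d$ and $X$ is compact.}
\end{itemize}

After a conjugation we may take $z=0$. The map $Ef=(\la f,e_\lambda\ra)_{\lambda\in\Lambda}$ from $\HH_\nu$ to $\ell^2(\Lambda)$ is bounded, by the sub-mean value inequality on disjoint balls about the points of $\Lambda$. Its kernel $\NN$ consists of the functions vanishing on $\Lambda$, and completeness means $\NN=0$. Let $\RR$ be the space of {\em relations}, that is, of all $c\in\ell^2(\Lambda)$ with
\[
\sum_\lambda c_\lambda h(\lambda)^{\nu/2}f(\lambda)=0\qquad\mbox{for all }f\in\HH_\nu .
\]
Both $\NN$ and $\RR$ are stable under multiplication by bounded holomorphic functions. Let $\Pi$ and $Q$ be the orthogonal projections onto them, and put
\[
\dim\NN=\frac1d\int_X\|\Pi e_x\|^2\,d\tau(x),\qquad \dim\RR=\|Q\delta_0\|^2 .
\]
By $\Gamma$-invariance, each number vanishes only if the corresponding space is zero. The first lemma is the usual trace computation, going back to Atiyah [14]; compare [7--10].

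\medskip\noindent{\bf Lemma 1.} {\em For any lattice in which the stabilizer of $0$ is trivial,}
\[
\dim\NN-\dim\RR=V/d-1. \tag{8}
\]

{\em Proof.} By (7), $E$ intertwines $U_\gamma$ with a unitary operator that permutes the coordinates of $\ell^2(\Lambda)$ up to phases. The same is true of the partial isometry $W$ in the polar decomposition of $E$. Put $f=W^*\delta_0$. Then $W^*\delta_{\gamma0}$ equals $U_\gamma^*f$ up to a phase, and $\|f\|^2=1-\dim\RR$. Hence
\[
1-\|\Pi e_x\|^2=\|We_x\|^2=\sum_{\gamma\in\Gamma}|\la e_{\gamma^{-1}x},f\ra|^2 .
\]
Integrate over $X$ and use (6). $\Box$

\medskip
From now until the end of Section 3 we assume (a) and (b) with $L\ge3$, and all constants depend only on $n$ and $\omega$. We localize near a point $x$ by means of the function
\[
\ell_x(w)=\frac{h(x)}{1-\la w,x\ra}=1-\la\varphi_xw,x\ra,\qquad |\ell_x|\le2,\quad\ell_x(x)=1 .
\]

\noindent{\bf Lemma 2.} {\em For $w\in B$ and $0\le r<1$,}
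\[
\int_S|\ell_{r\zeta}(w)|^{2n}\,d\sigma(\zeta)\le h(r)^n,\qquad
\sum_{x\in\Lambda}\frac{|\ell_x(w)|^{2n}}{(1+\rho(x,w))^2}\le C. \tag{9}
\]

{\em Proof.} Since $P[1]=1$, the integral equals $h(r)^{2n}h(rw)^{-n}\le h(r)^n$. The unit balls about the points of $\Lambda$ are disjoint, so the sum is at most a constant times the corresponding integral against $d\tau(x)$. By (2) and the first estimate, this integral is at most $2n\int_0^\infty(1+|t-\rho(0,w)|)^{-2}dt$. $\Box$

\medskip
The operator $A_t$ acts on the spectral value $n^2-s^2$ of the Laplacian by the spherical function, whose modulus is at most $C(1+t)e^{-(n-|{\rm Re}\,s|)t}$ [15]. Thus (b) gives $\delta>0$ with
\[
\|A_t\|_{L^2_0(X)\to L^2_0(X)}\le Ce^{-\delta t}. \tag{10}
\]
This is the only way in which (b) is used. It implies the following familiar counting estimate (compare [16]). Put $\Lambda_j=\{\lambda\in\Lambda:\ j\le\rho(0,\lambda)<j+1\}$.

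\medskip\noindent{\bf Lemma 3.} $\#\Lambda_j\le Ce^{2nj}(V^{-1}+e^{-\delta j})$.

\smallskip
{\em Proof.} Let $g$ be the indicator function of the union of the unit balls about the points of $\Lambda$. By (10), $\la A_tg,g\ra_{L^2(X)}\le C(V^{-1}+e^{-\delta t})$. Integrate this against the radial density in (2) over $\max(0,j-2)\le t\le j+3$. Every point of $\Lambda_j$ contributes the square of the volume of a unit ball to the left side. $\Box$

\section{Case of the Critical Volume}

This section proves the following statement.

\medskip\noindent{\bf Proposition.} {\em If $L$ is large enough and $V=d$, then $\NN=0$ and $\RR=0$.}

\medskip
By Lemma 1 it suffices to reach a contradiction from the assumption that both spaces are nonzero. We write $o(1)$ for quantities that tend to zero as $L\to\infty$, uniformly in $\Gamma$. A ball of radius $L/2$ embeds in $X$, so $V\to\infty$ with $L$. By (6), the number $\varepsilon=\nu-n$ satisfies
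\[
C^{-1}V^{-1}\le\varepsilon\le nV^{-1}. \tag{11}
\]
Fix conjugate exponents $q<2<q'$ by
\[
\frac1q=\frac12+\frac1{16n},\qquad\frac1{q'}=\frac12-\frac1{16n}.
\]
The argument has four steps.

\medskip\noindent{\bf I. Functions vanishing on the orbit.} We first show that a nonzero space $\NN$, however small its dimension, contains well controlled functions centred at a fixed proportion of all points.

\medskip\noindent{\bf Lemma 4.} {\em There is a $\Gamma$-invariant set $Y\subset B$, whose image in $X$ has measure at least $V/128$, with the following property. For each $x\in Y$ there is $F\in\HH_\nu$ such that $F\circ\varphi_x$ vanishes on $\Lambda$ and}
\[
F(0)=1,\qquad\|F_r\|_{q'}\le C(1-r)^{-1/4}\quad(0\le r<1). \tag{12}
\]

{\em Proof.} The function $k(x)=\|\Pi e_x\|^2$ is continuous, $\Gamma$-invariant, at most $1$, and not identically zero. If $k(x)>0$, put $f=U_{\varphi_x}\Pi e_x/\|\Pi e_x\|$. Then $\|f\|=1$, $|f(0)|^2=k(x)$, and $f$ vanishes on $\varphi_x\Lambda$. For every $y\in B$ the function $U_{\varphi_x}^{-1}(f\ell_y^n)$ lies in $\NN$. Therefore
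\[
h(y)^\nu|f(y)|^2\le k(\varphi_xy)\,\|f\ell_y^n\|^2 .
\]
Take $y=r\zeta$ with $r=\tanh t$. By (9), $\int_S\|f\ell_{r\zeta}^n\|^2d\sigma(\zeta)\le h(r)^n$. Put $s=q/(2-q)$ and $u=k^s$. H\"older's inequality gives
\[
\|f_r\|_q^{2s}\le h(r)^{-\varepsilon s}A_tu(x)\le e^{2\varepsilon st}A_tu(x). \tag{13}
\]
Since $|f(0)|\le\|f_r\|_q$, it follows that $u\le e^{2\varepsilon st}A_tu$ everywhere.

For the rest of this proof give $X$ total mass one, and let $\bar u>0$ be the mean of $u$. Fix $t$ so that the right side of (10) is at most $1/4$. For large $L$ we have $e^{2\varepsilon st}\le2$, so
\[
\|u\|_{L^2(X)}\le2\bar u+\tfrac12\|u\|_{L^2(X)},\qquad\mbox{that is,}\quad\|u\|_{L^2(X)}\le4\bar u .
\]
By the Paley--Zygmund inequality, $u\ge\bar u/2$ on a set of measure at least $1/64$. The function $\sum_{j\ge0}e^{-sj/4}A_ju$ has mean at most $C\bar u$, so it is at most $128\,C\bar u$ outside a set of measure $1/128$. Let $Y$ be the set where both inequalities hold.

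For $x\in Y$ put $F=f/f(0)$. By (13),
$\|F_{\tanh j}\|_q\le Ce^{(\varepsilon+1/8)j}\le Ce^{j/4}$ for all integers $j\ge0$. The means increase with $r$, so $\|F_r\|_q\le C(1-r)^{-1/8}$ for all $r$. By (3), $\|F_{r^2}\|_\infty\le C(1-r)^{-n/q}\|F_r\|_q$. Interpolating between $L^q$ and $L^\infty$, and using $n(1/q-1/q')=1/8$, we obtain (12). $\Box$

\medskip\noindent{\bf II. The harmonic function of a relation.} Take $c\in\RR$, $c\ne0$. By (9),
\[
\sum_{x\in\Lambda}\sum_{\lambda\in\Lambda}\frac{|c_\lambda\ell_x(\lambda)^n|^2}{(1+\rho(x,\lambda))^2}\le C\sum_{x\in\Lambda}|c_x|^2 .
\]
So for some $x$ with $c_x\neq0$ the inner sum is at most $C|c_x|^2$. Replace $c$ by the relation $c_\lambda\ell_x(\lambda)^n$, move $x$ to the origin by an element of $\Gamma$, and normalize. We obtain a relation with
\[
c_0=1,\qquad\sum_{\lambda\in\Lambda_j}|c_\lambda|^2\le C(1+j)^2. \tag{14}
\]
Put $\mu_\lambda=c_\lambda h(\lambda)^{\nu/2}$. Then $\sum\mu_\lambda f(\lambda)=0$ for all $f\in\HH_\nu$. Define functions on $S$ by
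$b_j=\sum_{\lambda\in\Lambda_j}|\mu_\lambda|P(\lambda,\cdot)$.

\medskip\noindent{\bf Lemma 5.} {\em For $p=q$ and $p=2$,}
\[
\|b_j\|_p\le C(1+j)\,e^{-\varepsilon j}\,(V^{-1}+e^{-\delta j})^{1/p-1/2}.
\]

{\em Proof.} Comparing the sum with an integral and using (2), we get $\sum_{\Lambda_j}h(\lambda)^nP(\lambda,\zeta)\le C$ for all $\zeta\in S$. Let $p'$ be the conjugate exponent. For $g\ge0$ it follows that
\[
\sum_{\Lambda_j}h(\lambda)^nP[g](\lambda)^{p'}\le\sum_{\Lambda_j}h(\lambda)^nP[g^{p'}](\lambda)\le C\|g\|_{p'}^{p'} .
\]
Now $\int b_jg\,d\sigma=\sum_{\Lambda_j}|\mu_\lambda|P[g](\lambda)$. By duality and H\"older's inequality,
\[
\|b_j\|_p^p\le C\sum_{\Lambda_j}|\mu_\lambda|^ph(\lambda)^{n(1-p)}
\le Ce^{-p\varepsilon j}\Big(\sum_{\Lambda_j}|c_\lambda|^2\Big)^{p/2}\big(e^{-2nj}\#\Lambda_j\big)^{1-p/2}.
\]
Apply (14) and Lemma 3. $\Box$

\medskip
Put $R=\lceil(\log V)^4\rceil$. Call $\lambda\in\Lambda$ {\em near} if $0<\rho(0,\lambda)<R$, and {\em far} if $\rho(0,\lambda)\ge R$. Define
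\[
b=\sum_{1\le j<R}b_j,\qquad\hat m=\sum_{j\ge R}b_j,\qquad m=\sum_{\lambda\ {\rm far}}\mu_\lambda P(\lambda,\cdot),\qquad M=P[m].
\]
By (a), $b_j=0$ for $1\le j\le L-1$. Hence Lemma 5 and (11) give
\[
\|b\|_q=o(1),\qquad\|m\|_2\le\|\hat m\|_2\le CV^2,\qquad|M(0)|\ge1/2. \tag{15}
\]
For the last estimate, apply the relation to $f=1$. This gives $M(0)=-1-\sum_{\rm near}\mu_\lambda$, and the sum has modulus at most $\|b\|_1$.

\medskip\noindent{\bf III. Oscillation on the set $Y$.} Fix a constant $K\ge12(n+2)+3$ so large that
\[
2q+(1-2\delta K)(1-q/2)<0. \tag{16}
\]
Put $T=K\log V$, $r_0=\tanh T$ and $J=\lceil(\log V)^2\rceil$. We measure the oscillation of $M$ about $x$ by
\[
D(x)=\Big(\int_S|M(\varphi_x(r_0\zeta))-M(x)|^q\,d\sigma(\zeta)\Big)^{1/q}.
\]

\noindent{\bf Lemma 6.} {\em If $x\in Y$ and $\rho(0,x)\le1+2JT$, then}
\[
|M(x)|\le C\Big(D(x)+P[b^q](x)^{1/q}+V^{-3}P[\hat m^q](x)^{1/q}+V^2h(x)^{n/2}+V^{-1}\Big). \tag{17}
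\]

{\em Proof.} We construct a test function which the relation annihilates exactly, but which has a nonzero boundary mean and some smoothness. The smoothness comes from the familiar gain for a Hankel operator with Lipschitz symbol.

Let $F$ be given by Lemma 4, and put $\psi(w)=1-\la w,x\ra$ and $\chi=\psi^{n+1}\bar\psi^{-n}$. The function $\xi^{n+1}\bar\xi^{-n}$ is Lipschitz on ${\mathbb C}$, so $\chi$ is bounded and Lipschitz on $\bar B$, uniformly in $x$. Let $H$ be the Bergman projection of $\bar\psi^nF$:
\[
H(w)=\int_B\frac{\bar\psi(y)^nF(y)}{(1-\la w,y\ra)^{n+1}}\,dv(y).
\]
The same kernel reproduces $F$, so
\[
\Phi(w):=\chi(w)\big(\bar\psi(w)^nF(w)-H(w)\big)
=\chi(w)\int_B\frac{\bar\psi(w)^n-\bar\psi(y)^n}{(1-\la w,y\ra)^{n+1}}\,F(y)\,dv(y). \tag{18}
\]
Put $\eta=V^{-12}$. Write $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ comes from $|y|\le1-\eta$ and $\Phi_2$ from $|y|>1-\eta$.

{\em Size and smoothness.} For $w\in\bar B$ let
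\[
F^\sharp(w)=\int_B\frac{|F(y)|\,dv(y)}{|1-\la w,y\ra|^{n+1/2}},
\]
and let $F^\flat$ be the same integral over $|y|>1-\eta$. The second estimate in (4) gives
\[
|\Phi|,\ |\Phi_1|\le CF^\sharp,\qquad|\Phi_2|\le CF^\flat,\qquad|H|\le2^n|F|+CF^\sharp .
\]
By the first estimate in (4) and Schur's test, the kernel $|1-rr'\la\zeta,\zeta'\ra|^{-n-1/2}$ defines an operator on $L^{q'}(\sigma)$ of norm at most $C(1-r')^{-1/2}$, for all $r\le1$. Combine this with (12) and integrate $(1-r')^{-3/4}$. We find
\[
\sup_{0\le r\le1}\|(F^\sharp)_r\|_{q'}\le C,\qquad\|F^\flat\|_{q'}\le C\eta^{1/4}=CV^{-3}. \tag{19}
\]
Since $F\in\HH_\nu$, it follows that $H\in\HH_\nu$. Also $\int|F|\,dv\le C$, so $\Phi_1$ and its Lipschitz constant on $\bar B$ are at most $C\eta^{-n-2}$.

{\em The boundary mean.} Note that $\bar\psi(\zeta)^{-n}$ is the Cauchy kernel for the point $x$. The mean value property and Cauchy's formula give, for fixed $y\in B$,
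\[
\int_S\chi(\zeta)\,\frac{\bar\psi(\zeta)^n-\bar\psi(y)^n}{(1-\la\zeta,y\ra)^{n+1}}\,d\sigma(\zeta)=1-\frac{h(x)^{n+1}}{1-\la x,y\ra}.
\]
The last fraction has modulus at most $2h(x)^n$. As $F(0)=1$, we get
\[
\int_S\Phi_1\,d\sigma=(1-\eta)^{2n}+O(h(x)^n). \tag{20}
\]

{\em The exact identity.} For a function $\Psi$ on the ball write $\Psi^x(w)=P(x,w)\Psi(\varphi_xw)$. We have $\psi\circ\varphi_x=\ell_x$ and $P(x,\cdot)=h(x)^{-n}|\ell_x|^{2n}$. Therefore
\[
\Phi^x=P(x,\cdot)\,\ell_x^{n+1}\,(F\circ\varphi_x)-h(x)^{-n}\ell_x^{2n+1}\,(H\circ\varphi_x).
\]
The first term vanishes on $\Lambda$, and the second belongs to $\HH_\nu$. Hence
\[
\sum_{\lambda\in\Lambda}\mu_\lambda\Phi^x(\lambda)=0. \tag{21}
\]
We now estimate the parts of this sum.

{\em The small parts.} The function $(F^\sharp)^x$ is an integral of moduli of functions holomorphic near $\bar B$, so it is dominated by its Poisson integral. With (3) and (19), this gives
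\[
\sum_{\rm near}|\mu_\lambda\Phi^x(\lambda)|\le C\int_Sb\,(F^\sharp)^x\,d\sigma
=C\int_S(b\circ\varphi_x)F^\sharp\,d\sigma\le CP[b^q](x)^{1/q}.
\]
The same argument with $F^\flat$ gives
\[
\sum_{\rm far}|\mu_\lambda\Phi_2^x(\lambda)|\le CV^{-3}P[\hat m^q](x)^{1/q}.
\]
The origin contributes $h(x)^n|\Phi(x)|\le Ch(x)^nP[F^\sharp](x)\le Ch(x)^{n/2}$.

{\em The main part.} The Lipschitz constant of $\Phi_1^x$ is at most $C(\eta h(x))^{-n-2}$, which is $\exp O((\log V)^3)$ by the bound on $\rho(0,x)$. For far points $h(\lambda)^{1/2}\le2e^{-R}$, and $\sum_{\rm far}|\mu_\lambda|\le CV^2$. So by (5) we may replace $\Phi_1^x(\lambda)$ by $P[\Phi_1^x](\lambda)$ with total error $O(V^{-1})$. Thus
\[
\sum_{\rm far}\mu_\lambda\Phi_1^x(\lambda)=\int_Sm\,\Phi_1^x\,d\sigma+O(V^{-1})=\int_S(m\circ\varphi_x)\,\Phi_1\,d\sigma+O(V^{-1}).
\]
By (5) and the choice of $K$, we have $|\Phi_1(\zeta)-P[\Phi_1](r_0\zeta)|\le C\eta^{-n-2}e^{-T}\le CV^{-3}$. So, with an error $O(V^{-3}P[\hat m](x))$, the last integral equals
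\[
\int_S(m\circ\varphi_x)(\zeta)\,P[\Phi_1](r_0\zeta)\,d\sigma(\zeta)=\int_SM(\varphi_x(r_0\zeta))\,\Phi_1(\zeta)\,d\sigma(\zeta).
\]
Here we used $P(r_0\zeta,\zeta')=P(r_0\zeta',\zeta)$ and (3). Since $\|\Phi_1\|_{q'}\le C$, the right side is $M(x)\int_S\Phi_1\,d\sigma+O(D(x))$.

Insert these estimates and (20) into (21). By (3) and (15), $|M(x)|h(x)^n\le CV^2h(x)^{n/2}$, and (17) follows. $\Box$

\medskip\noindent{\bf IV. The random walk.} Let $x_0$ be $\tau$-uniformly distributed in the ball $\rho(0,\cdot)<1$. Put $x_{j+1}=\varphi_{x_j}(r_0\zeta_j)$, where the $\zeta_j$ are independent with law $\sigma$. The transition operator is $A_T$, and $\rho(0,x_j)\le1+jT$. For $g\ge0$ on $S$ and for a $\Gamma$-invariant set $Z$ we have
\[
{\mathbb E}\,P[g](x_j)=\int_Sg\,d\sigma,\qquad{\mathbb E}\,h(x_{j+1})^n\le h(r_0)^n,\qquad{\mathbb P}(x_j\in Z)\le C\tau(\Gamma\backslash Z). \tag{22}
\]
The first formula is the mean value property. The second holds because, by (1), $A_T(h^n)(x)=h(x)^nh(r_0)^nh(r_0x)^{-n}$. The third holds because the initial ball embeds in $X$ and $A_T$ preserves integrals over $X$.

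The variables $M_j=M(x_j)$ form a martingale with mean $M(0)$. Write $|\xi|_q=({\mathbb E}|\xi|^q)^{1/q}$ and $a_j=|M_j|_q$. By (15) and (22),
\[
1/2\le a_0\le a_1\le\cdots\le a_{2J}\le({\mathbb E}|M_{2J}|^2)^{1/2}\le CV^2 .
\]
Hence there is an even $j<2J$ with $a_{j+2}\le(CV^2)^{1/J}a_j=(1+o(1))a_j$. For $i=j+1$ and $i=j+2$, conditioning on $x_j$ shows that $|(M_i+M_j)/2|_q\ge a_j$. The uniform convexity of $L^q$ then gives
\[
|M_{j+1}-M_j|_q=o(a_j),\qquad|M_{j+2}-M_{j+1}|_q=o(a_j). \tag{23}
\]

Apply (17) at $x_{j+1}$ on the event $x_{j+1}\in Y$, and take $L^q$ norms. We have $|D(x_{j+1})|_q=|M_{j+2}-M_{j+1}|_q$. By (22) and (15), the other terms have total norm at most
\[
\|b\|_q+V^{-3}\|\hat m\|_q+V^2h(r_0)^{n/2}+V^{-1}=o(1).
\]
Since $a_j\ge1/2$, (23) yields
\[
{\mathbb E}\,|M_j|^q\,1_Y(x_{j+1})=o(a_j^q). \tag{24}
\]

On the other hand, let $Z$ be the set where $A_T1_Y<1/256$. The mean of $1_Y$ on $X$ is at least $1/128$. So (10) and Chebyshev's inequality give $\tau(\Gamma\backslash Z)\le CV^{1-2\delta K}$. By H\"older's inequality, (22) and (16),
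\[
{\mathbb E}\,|M_j|^q1_Z(x_j)\le CV^{2q}\,V^{(1-2\delta K)(1-q/2)}=o(1).
\]
Consequently
\[
{\mathbb E}\,|M_j|^q\,1_Y(x_{j+1})={\mathbb E}\,|M_j|^q\,(A_T1_Y)(x_j)\ge\frac{a_j^q-o(1)}{256}.
\]
For large $L$ this contradicts (24). The Proposition is proved.

\section{Case of a Noncritical Volume}

We now deduce Theorem 1. Constants in this section may depend on $\Gamma$ and $\nu$. The number $d$ decreases from $\infty$ to $0$ as $\nu$ runs over $(n,\infty)$. Let $\nu_*$ be the value at which $d=V$, so that $V<d$ means $\nu<\nu_*$.

\medskip\noindent{\bf I. Completeness.} If $\nu\le\nu_*$, then $\HH_\nu\subset\HH_{\nu_*}$, so $\NN=0$ by the Proposition. A function vanishing at all but finitely many points of $\Lambda$ can be multiplied by a nonzero polynomial to give an element of $\NN$, so it is zero as well. If $\nu>\nu_*$, then $\NN\ne0$ by (8). This proves (i).

The conditions in (ii) and (iii) are necessary, for the following reasons. For $\nu\le\nu_*$ each state lies in the closed span of the others, by (i), so the system is not a Riesz sequence. For $\nu>\nu_*$ it is incomplete and so is not a frame. For $\nu=\nu_*$ there are no relations, and a frame without relations would be a Riesz sequence. Finally, if $X$ is not compact, there are points $x$ arbitrarily far from $\Lambda$. For these points $\sum_\lambda|\la e_x,e_\lambda\ra|^2=\sum_\lambda\cosh^{-2\nu}\rho(x,\lambda)$ is arbitrarily small, by comparison with the tail of a convergent integral.

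For sufficiency we use a version of Beurling's method of weak limits; compare [5]. Let $\nu\ne\nu_*$. For $\gamma\in\Gamma$ and $x=\gamma0$ put
\[
\Omega_\gamma(w)=|\ell_x(w)|^{2n}\,h(\gamma^{-1}w)^{|\nu-\nu_*|}.
\]
Then $\Omega_\gamma(x)=1$, and (9) gives
\[
\sum_{\gamma\in\Gamma}\Omega_\gamma(w)\le C. \tag{25}
\]
Below, $U_\gamma$ refers to the weight $\nu$, and $\|\cdot\|_*$ is the norm of $\HH_{\nu_*}$.

\medskip\noindent{\bf II. Riesz sequences.} Let $\nu>\nu_*$. Define $S_\gamma:\HH_{\nu_*}\to\HH_\nu$ by $S_\gamma g=\ell_x^n\,U_{\gamma^{-1}}g$. By (7),
\[
h(w)^\nu|S_\gamma g(w)|^2=\Omega_\gamma(w)\,(h^{\nu_*}|g|^2)(\gamma^{-1}w).
\]
The Cauchy--Schwarz inequality and (25) give $\|\sum S_\gamma g_\gamma\|^2\le C\sum\|g_\gamma\|_*^2$.

Suppose that the system is not a Riesz sequence. Then for each $\eta>0$ there is a unit vector $c\in\ell^2(\Lambda)$ for which the functional $\Xi(f)=\sum c_\lambda h(\lambda)^{\nu/2}f(\lambda)$ has norm at most $\eta$. We can write
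\[
\Xi(S_\gamma g)=\sum_\lambda c^\gamma_\lambda\,h(\lambda)^{\nu_*/2}g(\lambda),\qquad|c_\lambda^\gamma|^2=|c_{\gamma\lambda}|^2\,\Omega_\gamma(\gamma\lambda).
\]
By (25) and duality,
\[
\sum_\gamma\big(\|c^\gamma\|^2+\eta^{-2}\|\Xi\circ S_\gamma\|^2\big)\le C=C\sum_\gamma|c_0^\gamma|^2 .
\]
So for some $\gamma$ with $c_0^\gamma\ne0$ the term on the left is at most $C|c_0^\gamma|^2$. As $\eta\to0$, the vectors $c^\gamma/c^\gamma_0$ stay bounded in $\ell^2(\Lambda)$. A weak limit point is a relation for the weight $\nu_*$ which equals $1$ at the origin. This contradicts the Proposition and proves (ii).

\medskip\noindent{\bf III. Frames.} Let $\nu<\nu_*$ and let $X$ be compact. Suppose that for each $\eta>0$ there is $f\in\HH_\nu$ with $\|f\|=1$ and $\|Ef\|\le\eta$. The functions $g_\gamma=U_\gamma(f\ell_x^n)$ satisfy
\[
(h^{\nu_*}|g_\gamma|^2)(\gamma^{-1}w)=\Omega_\gamma(w)\,h(w)^\nu|f(w)|^2 .
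\]
Choose a relatively compact ball $B_0$ about the origin whose $\Gamma$-translates cover $B$. Then $\Omega_\gamma\ge C^{-1}$ on $\gamma B_0$. With (25), this gives
\[
\sum_\gamma\Big(\|g_\gamma\|_*^2+\eta^{-2}\sum_\lambda h(\lambda)^{\nu_*}|g_\gamma(\lambda)|^2\Big)\le C\sum_\gamma\int_{B_0}|g_\gamma|^2h^{\nu_*}\,d\tau<\infty .
\]
The same inequality therefore holds for a single $\gamma$ with $g_\gamma\neq0$. Normalize this function so that its integral over $B_0$ is one, and let $\eta\to0$. By Montel's theorem and Fatou's lemma, a subsequence converges to a nonzero element of $\HH_{\nu_*}$ vanishing on $\Lambda$. This contradicts the Proposition, and Theorem 1 is proved.

\medskip\noindent{\bf IV. Congruence subgroups.} Let ${\bf G}$ be a simply connected, absolutely simple matrix group over a totally real number field. Assume that ${\bf G}$ is $SU(n,1)$ at one infinite place and compact at the others. For a nonzero ideal ${\mathfrak a}$ let $\Gamma({\mathfrak a})\subset G$ be the image of the principal congruence subgroup of level ${\mathfrak a}$.

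\medskip\noindent{\bf Corollary.} {\em For every $z\in B$, statements} (i)--(iii) {\em hold for $\Gamma({\mathfrak a})$ and all $\nu>n$, with finitely many exceptional ideals ${\mathfrak a}$. If the quotients are compact, the exceptional set can be chosen independently of $z$.}

\smallskip
{\em Proof.} By property $(\tau)$ for congruence subgroups [17,18], condition (b) holds for all $\Gamma({\mathfrak a})$ with one $\omega>0$. Only finitely many integral matrices of ${\bf G}$ move a point of a given compact set by less than $L$. Each of them other than the identity is congruent to $1$ modulo only finitely many ideals. This gives (a). In the compact case the subgroups are normal, so it is enough to let $z$ range over a compact fundamental domain of the full integral group. $\Box$

\section{Case of a Lattice with a Small Fuchsian Subgroup}

For $n=1$ the criterion (i) holds for every lattice at every point with trivial stabilizer [7]. For $n=2$ this is no longer so.

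\medskip\noindent{\bf Theorem 2.} {\em For every $\theta>1/2$ there are a torsion-free lattice $\Gamma\subset PU(2,1)$, a point $z\in B$ and a number $\nu>2$ such that $V<\theta d$ and the system $\{e_\lambda\}_{\lambda\in\Gamma z}$ is incomplete.}

\smallskip
{\em Proof.} Let $\Gamma_0$ be the group of matrices over ${\mathbb Z}[i]$ that preserve the Hermitian form
\[
i(Z_1\bar Z_2-Z_2\bar Z_1)+|Z_3|^2 .
\]
Its image in $PU(2,1)$ is a lattice. It contains $SL(2,{\mathbb Z})$, acting on $Z_1,Z_2$ and preserving the disc $\Delta=\{Z_3=0\}$. Let $\Sigma\subset SL(2,{\mathbb Z})$ consist of the matrices whose diagonal entries are $\equiv1\pmod4$ and whose other entries are even. The group $\Sigma$ acts freely on $\Delta$, and the quotient is the thrice-punctured sphere. Its hyperbolic area is $2\pi$, which is volume $1/2$ in the normalization (2) for $n=1$.

For $k\ge1$ let $\Gamma_k$ be the product of $\Sigma$ and the principal congruence subgroup of $\Gamma_0$ of level $4^k$. These groups decrease, and their intersection fixes the vector $(0,0,1)$. The intersection is therefore not a lattice, so the volumes $V$ tend to infinity with $k$.

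Each $\Gamma_k$ is torsion-free. Indeed, let $g=1+2A\in\Gamma_k$ have finite order. An eigenvalue $\xi$ of $g$ is a root of unity for which $(\xi-1)/2$ is an algebraic integer, so $\xi=\pm1$ by Kronecker's theorem. Hence $g^2=1$ and $A^2=-A$. Modulo $2$, the only entries of $A$ that can be nonzero are $A_{12}$ and $A_{21}$. So $A^2$ is diagonal modulo $2$, and this forces $A\equiv0$. An idempotent divisible by $2$ is zero, so $g=1$. Scalar matrices in $\Gamma_0$ have finite order, so $\Gamma_k$ embeds in $PU(2,1)$.

Choose coordinates in which $\Delta=\{w_2=0\}$, and take $z=0$. The states $e_x$, $x\in\Delta$, have the same scalar products as the coherent states of the disc with the same $\nu$. Lemma 1 for $n=1$ shows that the relations supported on $\Sigma z$ have dimension at least $1-(\nu-1)/2$. They are also relations for $\Gamma_kz$, so $\dim\RR\ge1-(\nu-1)/2$. Lemma 1 for $n=2$ now gives
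\[
\dim\NN\ge\frac Vd-\frac{\nu-1}2=\frac{\nu-1}2\,\big((\nu-2)V-1\big).
\]
Take $\nu=2+\alpha/V$ with $1<\alpha<2\theta$. Then $\NN\ne0$, while $V/d=\alpha(1+\alpha/V)/2<\theta$ for large $k$. $\Box$

\medskip
The lattices $\Gamma_k$ are congruence subgroups, so they satisfy (b) with one value of $\omega$. Thus hypothesis (a) of Theorem 1 cannot be replaced by the requirement that the volume be large.

We do not know whether hypothesis (b) can be dropped. Our proof also does not reach bounded symmetric domains of higher rank, whose boundary contains complex submanifolds along which the functions $\ell_x$ do not localize. In that setting property (T) supplies the spectral gap for simple groups, and it is natural to ask whether Perelomov's criterion holds there for all but finitely many lattices, at almost every base point.

\end{document}
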